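# On the relaxation on the line to ground states of the pure power NLS with $1<p<5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the focusing pure power Nonlinear Schrödinger equation on the line, for all mass subcritical exponents outside a countable set. We prove that an $H^1$ perturbation of size $\delta$ of a ground state converges locally to the manifold of ground states, up to an error $\exp(-\delta^{-c})$. There is no restriction on the number of internal modes, which is unbounded as $p\to1$. Neither a Fermi Golden Rule nor any numerical information is assumed. As a consequence, there are no well localized breathers near a ground state. The damping comes from the lack of smoothness of the nonlinearity: excited internal modes create zeros in the tail of the solution, and these zeros radiate.

## 1. Introduction

This paper concerns the Nonlinear Schrödinger equation (NLS) on the line
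$$i\partial_tu+\partial_x^2u=-f(u),\qquad f(u)=|u|^{p-1}u,\qquad 1<p<5. \tag{1.1}$$
It is globally well posed in $H^1$, and it preserves mass, momentum and the energy $\mathbf E(u)=\frac12\|u_x\|_2^2-\frac1{p+1}\|u\|_{p+1}^{p+1}$. Its solitary waves are the images under the symmetries of $e^{it}\phi(x)$, where
$$\phi(x)=\Big(\frac{p+1}2\Big)^{\frac1{p-1}}\operatorname{sech}^{\frac2{p-1}}\Big(\frac{p-1}2x\Big)=c_\phi e^{-|x|}\big(1+O(e^{-(p-1)|x|})\big).$$
We write $\phi_\omega(x)=\omega^{\frac1{p-1}}\phi(\sqrt\omega x)$. By scaling it suffices to perturb $\phi$. The starting point is classical, see [1, 16] and [7, §3].

**Theorem 1.1 (Orbital Stability).** *If $\|u(0)-\phi\|_{H^1}\le\delta$ and $\delta$ is small, then for all $t\in\mathbb R$*
$$u(t,x)=e^{i\vartheta+\frac i2v(x-D)}(\phi_\omega+\eta)(x-D),\qquad \|\eta\|_{H^1}+|\omega-1|+|v|\lesssim\delta. \tag{1.2}$$
*Here $\vartheta,\omega,v,D$ are $C^1$ in $t$, and $\eta(t)$ is symplectically orthogonal to $i\phi_\omega,\ \partial_\omega\phi_\omega,\ \partial_x\phi_\omega,\ ix\phi_\omega$.*

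Asymptotic stability asks whether $\eta(t)$ tends to zero locally. The linear obstruction lies in the linearization
$$\mathcal L=\begin{pmatrix}0&L_-\\-L_+&0\end{pmatrix},\qquad L_+=-\partial_x^2+1-p\phi^{p-1},\qquad L_-=-\partial_x^2+1-\phi^{p-1}.$$
It has finitely many eigenvalues $i\lambda_j$ with $0<\lambda_j<1$, the *internal modes*. Their number tends to infinity as $p\to1$, see Chang et al. [2]. Let $\Lambda\subset\mathbb R$ be the additive group generated by the $\lambda_j$. Let $\mathbf F$ be the set of $p\in(1,5)$ such that:

1. $p$ is irrational;
2. $\mathcal L\xi=i\xi$ has no nonzero bounded solution;
3. $1\notin\Lambda$.

**Proposition 1.2.** *The set $(1,5)\setminus\mathbf F$ is countable.*

The main result is the following.

**Theorem 1.3.** *For every $p\in\mathbf F$ there are $c,K,\delta_0>0$ with the following property. Let $\|u(0)-\phi\|_{H^1}\le\delta\le\delta_0$, and set $\mathbf a(t)=\|\eta(t)\|_{L^\infty(|x|\le\delta^{-c})}$. Then*
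$$\limsup_{t\to+\infty}\mathbf a(t)\le\exp(-\delta^{-c}), \tag{1.3}$$
$$\int_0^S\mathbf a(t)^K\,dt\lesssim\delta+S\exp(-\delta^{-c})\quad\text{for all }S>0. \tag{1.4}$$
*Moreover $v_+=\lim_{t\to+\infty}D(t)/t$ exists, and*
$$\limsup_{t\to+\infty}|v(t)-v_+|\le\exp(-\delta^{-c}). \tag{1.5}$$

Notice that $\eta$ includes all the internal modes. Chang et al. [2, §1] ask whether (1.1) has breathers. Near the ground state we obtain an exact rigidity statement.

**Corollary 1.4.** *For every $p\in\mathbf F$ there is $s\geq1$ such that for every $M_0$ there is $\delta_1>0$ with the following property. If $\|u(0)-\phi\|_{H^1}\le\delta_1$ and $\sup_{t\ge0}\inf_{x_0}\|\langle x-x_0\rangle^su(t)\|_{2}\le M_0$, then $u$ is a solitary wave.*

**Remark 1.5.** Theorem 1.3 falls short of asymptotic stability. The right hand side of (1.3) is not zero, and convergence of $\omega(t)$ is not claimed. The error appears because the focusing nonlinearity restricts the virial inequality to lengths $\delta^{-c}$, while the zeros produced by modes of size $\epsilon$ lie at distance about $\log(1/\epsilon)$. We do not know whether the error can be removed for $p$ close to $1$. For $p=3$ the bound (1.3) is false, because of bound two-solitons.

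Internal modes are usually damped through the nonlinear Fermi Golden Rule (FGR) of Sigal [14] and Soffer and Weinstein [15], which is the nonvanishing of certain resonant coefficients. For (1.1), Cuccagna and Maeda proved asymptotic stability in this way in three situations:

* for $0<|p-3|\ll1$, in [5];
* for even data and certain $p\in(4,5)$, under hypotheses, in [6];
* for generic $p$ with $0\le2-p\ll1$, assuming numerical results of [2], in [7].

Martel [11] and Rialland [12] treat other perturbations of the cubic equation. See also Collot and Germain [3] and the survey [8]. Where [5, 6, 7] apply, their conclusion is stronger than ours. They all concern a single internal mode and an FGR of order at most four. As $p\to1$, both the number of modes and the order of the FGR are unbounded, while $f$ is barely $C^1$. We know of no earlier relaxation result in that regime.

The proof has three ingredients.

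The first is borrowed. It is the virial inequality of Kowalczyk, Martel and Muñoz [9], combined with a smoothing estimate as in [5, 6, 7]. It shows that the solution cannot keep radiating.

The second replaces the FGR. Internal modes decay more slowly in space than $\phi$, so they overtake it at some distance $x_*$. In [7] this region contributes an error term, while here it gives the main term. Near $x_*$ the solution is close to a multiple of a solution $U$ of the free Schrödinger equation. The phase of $U$ rotates at different speeds on the two sides of $x_*$, so $U$ has a zero of nonzero index. For irrational $p$, the singularity of $f(U)$ at such a zero always emits high frequency waves, however degenerate the zero is. No resonant coefficient has to be computed.

The third is an almost convexity property of a potential of the mass density. It turns the time averaged bound (1.4) into (1.3).

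## 2. Linearization

We identify $\mathbb R^2$ with $\mathbb C$. Then $\mathcal Lw=i(w_{xx}-w+Df(\phi)w)$, where
$$Df(\phi)w=V_1w+V_2\bar w,\qquad V_1=\tfrac{p+1}2\phi^{p-1},\qquad V_2=\tfrac{p-1}2\phi^{p-1}.$$
The following facts are standard, see [2, 7, 16]. The spectrum of $\mathcal L$ is imaginary. The generalized kernel equals $\ker\mathcal L^2$ and has dimension four. The eigenvalues $\pm i\lambda_j$ are semisimple. All the corresponding eigenfunctions decay exponentially, together with their derivatives.

We denote by $P_0$, $P_d$ and $P_c=1-P_d$ the projections on the generalized kernel, on the whole discrete part and on the continuous part. The group $e^{t\mathcal L}$ preserves $\Omega(w,w')=\operatorname{Im}\int w\overline{w'}$, and the projections are symmetric for $\Omega$.

The next lemma uses the positivity argument known for embedded eigenvalues, see [4, 10].

**Lemma 2.1.** *Let $\mathcal L\xi=i\lambda\xi$ with $\lambda>0$ and $0\ne\xi\in L^2$. Then $\lambda<1$, and for large $x$*
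$$|\xi(x)|+|\xi(-x)|\gtrsim e^{-x\sqrt{1-\lambda}}\|\xi\|_2 .$$
*The eigenspace has dimension at most one in each parity.*

*Proof.* Write $\xi=(g,-ih)$, so that $L_+g=-\lambda h$ and $L_-h=-\lambda g$. By Levinson's theorem there is a solution asymptotic to $(1,1)e^{-x\sqrt{1+\lambda}}$ at $+\infty$. If $\lambda\ge1$, it spans the solutions decaying at $+\infty$. If $\lambda<1$, it spans those which are $o(e^{-x\sqrt{1-\lambda}})$. So it suffices to show that this solution is neither even nor odd. It satisfies
$$\phi^2\Big(\frac h\phi\Big)'=-\lambda\int_x^\infty\phi g,\qquad \phi'^2\Big(\frac g{|\phi'|}\Big)'=-\lambda\int_x^\infty|\phi'|h\qquad(x>0).$$
Hence $g$ and $h$ stay positive on $(0,\infty)$, and $h(0)>0>h'(0)$. ∎

From now on, except in Section 8, $p\in\mathbf F$. Set $\|g\|_{L^{2,s}}=\|\langle x\rangle^sg\|_2$. The first estimate below is due to Krieger and Schlag [10, Prop. 8.1], and the second is proved in [6]. Both are stated in [7, §2], and both use only condition 2 and the absence of embedded eigenvalues.

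**Proposition 2.2.** *We have*
$$\|e^{t\mathcal L}P_cg\|_{L^{2,-2}}\lesssim\langle t\rangle^{-3/2}\|g\|_{L^{2,2}}, \tag{2.1}$$
$$\Big\|\int_0^te^{(t-s)\mathcal L}P_cg(s)\,ds\Big\|_{L^2(\mathbb R,L^{2,-2})}\lesssim\|g\|_{L^2(\mathbb R,L^{2,3/4})}. \tag{2.2}$$

**Notation.**

1. We fix an even $\chi\in C_c^\infty$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$, and set $\chi_R=\chi(\cdot/R)$.

2. We use a large integer $n$ and parameters
$$R\ge e^n,\qquad A=R^n,\qquad T=A^8,\qquad\delta=A^{-n}. \tag{2.3}$$
Constants $C$ and implicit constants are independent of $n$ and $R$. Thus $R^C\ll A$, $A^C\ll\delta^{-1}$ and $\delta^{-C}\ll e^{\sqrt R}$. At the end $n$ is fixed in terms of $p$, and $R=\delta^{-1/n^2}$.

3. Let $q$ be a real monic polynomial with roots in $i\Lambda$. Then $\mathcal P_q$ denotes the functions $W(t,x)$ with $q(\partial_t)W=0$. These are finite sums $\sum c_{\nu,l}(x)t^le^{-i\nu t}$ with $\nu\in\Lambda$. Sums, products and conjugates of such functions are of the same kind, for another $q$.

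4. Let $q_d(s)=s^2\prod_j(s^2+\lambda_j^2)$. A *filter for $q$* is a finite measure $\mu=(qq_d)(\partial_t)\mathsf k$, with $\mathsf k$ a real function supported in $[0,1]$. Convolutions with filters are taken in time. Cutting off the forward fundamental solution of $(qq_d)(\partial_t)$ gives a filter $\mu_0$ such that
$$\mu_0*V=V-\mathsf k_0*V,\qquad \mathsf k_0\in C_c^\infty(0,1).$$

**Lemma 2.3.** *Let $V_t=\mathcal LV+g$, with $V$ and $g$ supported in $|x|\le2R$ and $O(1)$ in $L^2(\mathbb R)$ at each time. Then*
$$\|P_cV(t)\|_\infty\le R^C\big(\|g\|_{L^2([t-R^5,t]\times\mathbb R)}+e^{-\sqrt R}\big). \tag{2.4}$$
*If $g-g'\in\mathcal P_q$ and $\mu$ is a filter for $q$, then*
$$\|\mu*V(t)\|_\infty\le R^C\big(\|g'\|_{L^2([t-2R^5,t]\times\mathbb R)}+e^{-\sqrt R}\big). \tag{2.5}$$
*The hypotheses are needed only on the time intervals shown.*

*Proof.* For $|x|\ge2R$ we have $P_cV=-P_dV$. Hence
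$$\|P_cV\|_{L^{2,2}}\lesssim R^4\|P_cV\|_{L^{2,-2}}+e^{-\sqrt R}.$$
Let $\mathsf n(s)=\|P_cV(s)\|_{L^{2,2}}$, and let $G$ be the bracket in (2.4). Duhamel's formula on an interval of length $R^3$ and (2.1) give
$$\mathsf n(s)\le CR^{-1/2}\,\mathsf n(s-R^3)+R^CG.$$
Iterating about $R$ times gives $\mathsf n\le R^CG$ on $[t-1,t]$. Now use Duhamel's formula for the free group on $[t-1,t]$:
$$\|P_cV(t)\|_\infty\lesssim R^CG+R^{1/2}\int_0^1s^{-1/2}\|g(t-s)\|_2\,ds.$$
Splitting the integral at $s=e^{-R}$ yields (2.4).

Applied to $\mu*V$, whose source is $\mu*g'$, (2.4) bounds $P_c\,\mu*V$. Since $q_d(\mathcal L)P_d=0$, we have $q_d(\partial_t)P_dV=\tilde q(\partial_t,\mathcal L)P_dg$ for a polynomial $\tilde q$ of lower degree than $q_d$. So $P_d\,\mu*V$ is the convolution of $P_dg'$ with a bounded kernel supported in $[0,1]$. This gives (2.5). ∎

## 3. Modulation, main estimates and proof of Theorem 1.3

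The usual modulation equations for (1.2) give
$$|\dot\omega|+|\dot v|+|\dot D-v|+|\dot\vartheta-\omega-v^2/4|\lesssim\|e^{-|x|/4}\eta\|_2. \tag{3.1}$$
Set $\rho=|u|^2$, $\mathbf j=2\operatorname{Im}(\bar uu_x)$ and $c_p=2\frac{p-1}{p+1}$. Then
$$\rho_t+\mathbf j_x=0,\qquad\mathbf j_t+\partial_x\big(4|u_x|^2-\rho_{xx}-c_p|u|^{p+1}\big)=0. \tag{3.2}$$

**The moving frame.** Let $\Phi_0(x)=x\chi_R(x)$. Let $Y(t)$ be the point near $D(t)$ at which $\int\Phi_0(x-Y)\rho\,dx=0$. By (3.2), $Y\in C^2$ and $|Y-D|+|\dot Y|\lesssim R\delta$. Define
$$\tilde u(t,x)=e^{-\frac i2\dot Yx}u(t,x+Y),\qquad\zeta(x)=\min\big(e^{(|x|-R)/\sqrt R},\,e^{-(|x|-R)/A}\big),\qquad z=\zeta\tilde u,$$
$$b^2=|z(R)|^2+|z(-R)|^2,\qquad B^2=\|z_x\|_2^2+b^2+e^{-\sqrt R},$$
$$\mathcal I(t)=\int\varphi(x-Y)(\mathbf j-\dot Y\rho)\,dx,\qquad\varphi(x)=\int_0^x\zeta^2.$$
Integrating $z_x$ from $\pm R$ gives
$$|\tilde u(x)|\lesssim|x|^{1/2}B\ \text{ for }R-2\le|x|\le3A,\qquad\|\tilde u_x\|_{L^2(R-2\le|x|\le3A)}\lesssim B. \tag{3.3}$$

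**Proposition 3.1 (Virial Inequality).** *We have $|\mathcal I|\le\delta$ and*
$$\dot{\mathcal I}\ge\|z_x\|_2^2-CR^{-1/2}b^2-Ce^{-\sqrt R}.$$

**The frozen frames.** Fix a time $t_0$. Consider the symmetry of (1.1) which sends $e^{it}\phi$ to the solitary wave whose parameters at time $t_0$ are those in (1.2). Write $u$ as the image under this symmetry of a solution $e^{it}(\phi+w(t,x))$. The new time $t$ corresponds to the original time $t'=t_0+t/\omega(t_0)$.

Set $I_j=[-jT,jT]$. By (1.2) and (3.1),
$$P_0w(0)=0,\qquad\|w(t)\|_{H^1}\lesssim\delta\langle t\rangle\le\delta^{1/2}\quad\text{on }I_R. \tag{3.4}$$
With $\Sigma=\{x:\ ||x|-R|\le1\}$, put
$$\beta(t)=\|w_x\|_{L^2(R-1\le|x|\le2A)}+\|w\|_{L^\infty(\Sigma)}+e^{-\sqrt R/2},\qquad\bar\beta^2=\frac1T\int_{I_R}\beta^2\,dt.$$
On $I_R$ the two frames differ by a translation, a dilation and a boost, all of size $O(\delta^{1/2})$. So (3.3) gives, with $z,b,B$ evaluated at $t'$,
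$$\beta\lesssim B,\qquad b\lesssim\|w\|_{L^\infty(\Sigma)}+e^{-R/2},\qquad\|w_x\|_{L^2(\Sigma)}\lesssim\|z_x\|_2+R^{-1/2}B. \tag{3.5}$$

**Proposition 3.2 (Damping Inequalities).** *There is $K=K(p)$ such that, if $n$ is large enough, then for every $t_0$*
$$\|w(0)\|_{L^\infty(|x|\le R)}^K\lesssim R^{-1}\bar\beta^2, \tag{3.6}$$
$$\int_{I_1}\|w\|_{L^\infty(\Sigma)}^2\,dt\lesssim\int_{I_2}\|w_x\|_{L^2(\Sigma)}^2\,dt+R^{-2}T\bar\beta^2. \tag{3.7}$$

**Proposition 3.3 (Almost Convexity).** *Let $\theta=16/(15+p)<1$. Let $G(t)$ be either $Y(t)$ or $A^{-2}\int_0^t\mathcal I$. Then $\ell=\lim_{t\to+\infty}G(t)/t$ exists, and*
$$\limsup_{t\to+\infty}|G(t+s)-G(t)-\ell s|\lesssim s^\theta\qquad\text{for all }s\ge1.$$

*Proof of Theorem 1.3.* Fix $n$ as in Proposition 3.2. Let $\varpi(t)=e^{-|t-t_1|/S}$ with $S\ge RT$. Multiply (3.7) by $\varpi(t_0)/T$, integrate in $t_0$ and use (3.5). This gives
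$$\int\varpi b^2\lesssim\int\varpi\|z_x\|_2^2+R^{-1}\int\varpi B^2.$$
Hence $\int\varpi B^2\lesssim\int\varpi\|z_x\|_2^2+Se^{-\sqrt R}$. We can then absorb the term $R^{-1/2}b^2$ in Proposition 3.1, and obtain
$$\int\varpi B^2\lesssim\Big|\int\varpi\dot{\mathcal I}\Big|+Se^{-\sqrt R}. \tag{3.8}$$
Let $\mathbf a_R=\|\eta\|_{L^\infty(|x|\le R/2)}$. By (3.6) and (3.5), both $\int\varpi\,\mathbf a_R^K$ and $\mathbf a_R(t_1)^K$ are $O(\int\varpi B^2)$. Since $|\int\varpi\dot{\mathcal I}|\le2\delta$, this proves (1.4) with $c=1/(3n^2)$.

Next, let $\mathcal J=\int_0^t\mathcal I$. Then
$$\int\varpi\dot{\mathcal I}=S^{-2}\int_0^\infty e^{-s/S}\big(\mathcal J(t_1+s)+\mathcal J(t_1-s)-2\mathcal J(t_1)\big)\,ds.$$
By Proposition 3.3 and Fatou's lemma, the upper limit of its modulus as $t_1\to+\infty$ is $O(A^2S^{\theta-1})$. Taking $S=e^{\sqrt R/2}$ in (3.8), we get $\limsup\mathbf a_R\le e^{-c'\sqrt R}$ for some $c'=c'(p)>0$. This proves (1.3).

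Finally, $v_+$ exists by Proposition 3.3. For large $t$, (3.1) gives
$$v(t)=\frac{D(t+s)-D(t)}s+O\big(se^{-c'\sqrt R}\big).$$
Proposition 3.3 with $s=e^{c'\sqrt R/2}$ now yields (1.5). ∎

*Proof of Corollary 1.4.* Take $s=3/c$. After a boost and a scaling, $u$ has zero momentum and the same mass as $\phi$. Its center of mass is then constant, so $\int x^2\rho$ is bounded for $t\ge0$.

Let $\delta$ be the $H^1$ distance from $u(0)$ to $\{e^{i\vartheta}\phi(\cdot-D)\}$, and suppose $\delta>0$. By coercivity [16], $\mathbf E(u)-\mathbf E(\phi)\gtrsim\delta^2$. By (1.3) and the weighted bound, $\|\eta(t)\|_2=O(\delta^3)$ for large $t$, with a constant depending on $M_0$. Conservation of mass then gives $\omega=1+O(\delta^3)$. Therefore, for large $t$,
$$\frac{d^2}{dt^2}\int x^2\rho=16\,\mathbf E(u)+\frac{4(5-p)}{p+1}\|u\|_{p+1}^{p+1}=16\big(\mathbf E(u)-\mathbf E(\phi)\big)+O(\delta^3)\gtrsim\delta^2.$$
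This contradicts the boundedness of $\int x^2\rho$. Hence $\delta=0$. ∎

## 4. High energies: proof of Proposition 3.1

For a bounded weight $\mathsf h$ with bounded Lipschitz derivative, (3.2) gives
$$\frac d{dt}\int\mathsf h(x-Y)(\mathbf j-\dot Y\rho)=\int\mathsf h'\big(4|\tilde u_x|^2-c_p|\tilde u|^{p+1}\big)+\int\mathsf h''\,\partial_x|\tilde u|^2-\ddot Y\int\mathsf h|\tilde u|^2 .$$
For $\mathsf h=\Phi_0'$ the left side vanishes and $\int\mathsf h|\tilde u|^2\sim1$. Since $\mathsf h'$ is then supported in $R\le|x|\le2R$, (3.3) gives $|\ddot Y|\lesssim B^2$.

We have $|\varphi|\lesssim A$ everywhere and $|\varphi|\lesssim Re^{-\sqrt R}$ on $|x|\le R/2$. Hence $|\mathcal I|+|\int\varphi|\tilde u|^2|\lesssim A\delta^2$. Taking $\mathsf h=\varphi$ and writing the result in terms of $z$, we get
$$\dot{\mathcal I}=4\|z_x\|_2^2+2\int(\log\zeta)''|z|^2-c_p\int\zeta^2|\tilde u|^{p+1}+O(A\delta^2B^2).$$
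The negative part of the measure $(\log\zeta)''$ consists of masses $R^{-1/2}+A^{-1}$ at $\pm R$. So the second term is at least $-CR^{-1/2}b^2$.

For the third term, note that $|\tilde u|\lesssim\delta$ on $|x|\ge R/2$. The region $|x|\le R$ therefore contributes $O(e^{-\sqrt R}+\delta^{p-1}R^2B^2)$. On $x\ge R$ we integrate by parts as in [9], dropping a boundary term of favorable sign:
$$Q:=\int_R^\infty e^{(p-1)(x-R)/A}|z|^{p+1}\lesssim A\int_R^\infty\zeta|\tilde u|^p|z_x|\lesssim A\,\delta^{\frac{p-1}2}Q^{1/2}\|z_x\|_2 .$$
Thus $\int_R^\infty\zeta^2|\tilde u|^{p+1}=Q\lesssim A^2\delta^{p-1}\|z_x\|_2^2$. The region $x\le-R$ is treated in the same way. By (2.3), the proposition follows. ∎

## 5. Low energies and internal modes: proof of Proposition 3.2

Set $\mathcal N(w)=f(\phi+w)-f(\phi)-Df(\phi)w$, so that $w_t=\mathcal Lw+i\mathcal N(w)$. For $R\le|x|\le2A$ we have $|w|\lesssim|x|^{1/2}\beta$. By (3.4), in the same region $|\mathcal N(w)|\lesssim(\phi+|w|)^p\lesssim A^{-2}\beta$. Hence on $I_R$
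$$\begin{aligned}(\partial_t-\mathcal L)(\chi_Rw)&=i1_{|x|\le R}\,\mathcal N(w)+g_R,&\quad\|g_R\|_2&\lesssim\beta,\\(\partial_t-\mathcal L)(\chi_Aw)&=i1_{|x|\le R}\,\mathcal N(w)+g_A,&\quad\|g_A\|_{L^{2,3/4}}&\lesssim A^{-1/4}\beta.\end{aligned} \tag{5.1}$$

We measure $w$ by the height at which it can compete with $\phi$. Fix $\gamma>0$ smaller than $1/2$, than $p-1$ and than every $1-\sqrt{1-\lambda_j}$. Fix an integer $M\ge2p/\gamma$. For $\epsilon>0$ set
$$\mathfrak m_\epsilon(x)=\epsilon^\gamma\max(c_\phi e^{-|x|},\epsilon)^{1-\gamma}.$$
Let $\epsilon_j$ be the least $\epsilon\ge e^{-\sqrt R}$ such that $|w|\le\mathfrak m_\epsilon$ on $I_j\times[-R,R]$. Then $\epsilon_j$ is nondecreasing in $j$, and $\epsilon_j\lesssim\delta^{1/2}$ for $j\le R$.

In the next three lemmas, $2\le j\le R-1$ and
$$\epsilon=\epsilon_{j+1},\qquad \mathfrak m=\mathfrak m_\epsilon,\qquad x_*=\log(c_\phi/\epsilon)\le2\sqrt R.$$
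Let $\mathcal T_\phi(w)$ be the Taylor polynomial of degree $M$ of $w\mapsto f(\phi+w)$. We split
$$\mathcal N(w)=\Pi(w)+\mathcal R(w),\qquad\mathcal R(w)=f(\phi+w)-1_{|x|\le x_*}\mathcal T_\phi(w).$$
Here $\Pi$ is a polynomial in $w,\bar w$ with coefficients depending on $x$. For $|x|\le x_*$ we have $|\mathcal R(w)|\lesssim\phi^{p-M-1}|w|^{M+1}$ and $\mathfrak m/\phi\sim(\epsilon/\phi)^\gamma$. It follows that, for all $x$ and $|w|\le2\mathfrak m$,
$$|\mathcal R(w)|\lesssim\epsilon^p,\qquad|\nabla_w\Pi(w)|\lesssim\epsilon^\gamma,\qquad|\mathcal N(w)|\lesssim\epsilon^{2\gamma}. \tag{5.2}$$

**Lemma 5.1.** *There are $q$, depending only on $p$, and $W,P\in\mathcal P_q$ such that on $I_{j+1/2}\times[-R,R]$*
$$|w-W|\le A^C(\epsilon^p+\bar\beta),\qquad|\Pi(w)-P|\le\epsilon^{\gamma/2}(\epsilon^p+\bar\beta).$$

*Proof.* Suppose that $|w-W|\le\mathsf e$ on a subinterval of $I_{j+1}$, for some $W$ in some class $\mathcal P_q$. Replacing $W(\cdot,x)$ by $0$ where $\mathfrak m(x)<\mathsf e$, we may assume $|W|\le2\mathfrak m$. By (5.2), $\Pi(w)=\Pi(W)+O(\epsilon^\gamma\mathsf e)$. Moreover $\Pi(W)\in\mathcal P_{q'}$, with $q'$ depending only on $q$.

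Apply (2.5) to $\chi_Rw$ with the two filters $\mu_0$ and $(q'q_d)(\partial_t)\mathsf k_0$ for $q'$. After shortening the interval by $2R^5$, both $w-\mathsf k_0*w$ and $(q'q_d)(\partial_t)(\mathsf k_0*w)$ are bounded by $A^C(\epsilon^\gamma\mathsf e+\epsilon^p+\bar\beta)$. Solving this ordinary differential equation in $t$ loses only a power of $RT$, since the roots of $q'q_d$ are imaginary. We obtain $W'\in\mathcal P_{q'q_d}$ with
$$|w-W'|\le A^C(\epsilon^\gamma\mathsf e+\epsilon^p+\bar\beta).$$
Start from $W=0$ and $\mathsf e\sim\epsilon^\gamma$, and repeat this step $M$ times. ∎

**Lemma 5.2.** *Let $\mu$ be a fixed filter for this $q$, and set $g_0=i1_{|x|\le R}\,\mu*\mathcal N(w)$. There is an interval $J$ with $I_{j+1/4}\subset J\subset I_{j+1/3}$ such that*
$$\|\mu*w\|_{L^2(J\times\Sigma)}\le R^{C_0}T^{1/2}\big(\epsilon^p+A^{-1/4}\bar\beta\big), \tag{5.3}$$
$$\Big\|\int_Je^{(t-s)\mathcal L}P_cg_0(s)\,ds\Big\|_{L^2(J,L^{2,-2})}\le R^{C_0}T^{1/2}A^{-1/4}(\epsilon^p+\bar\beta). \tag{5.4}$$

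*Proof.* Let $V=\chi_A\,\mu*w$, so that $V_t=\mathcal LV+g_0+\mu*g_A$. Since $\mu*P=0$, we have $|g_0|\lesssim\epsilon^p+\epsilon^{\gamma/2}\bar\beta$.

By Chebyshev's inequality we can choose the endpoints $t_\pm$ of $J$ so that $(|\mu|*\beta)(t_\pm)$ and $\|\beta\|_{L^2(t_\pm-2R^5,\,t_\pm)}$ are at most $R^C\bar\beta$. Use (2.5) on $|x|\le R$, and $|w|\lesssim|x|^{1/2}\beta$ elsewhere. This gives
$$\|V(t_\pm)\|_{L^{2,2}}\le R^CA^3(\epsilon^p+\bar\beta).$$
Recall that $T^{1/2}=A^4$. Duhamel's formula, (2.1), (2.2) and (5.1) show that for both signs
$$\Big\|P_cV(t)-\int_{t_\pm}^te^{(t-s)\mathcal L}P_cg_0\,ds\Big\|_{L^2(J,L^{2,-2})}\le R^CT^{1/2}A^{-1/4}(\epsilon^p+\bar\beta).$$
Subtracting the two expressions gives (5.4). Either of them, together with (2.2), gives (5.3), because $P_dV=O(e^{-\sqrt R})$ on $\Sigma$. ∎

Estimate (5.4) says that the source $g_0$ hardly radiates when $\bar\beta$ is comparable to $\epsilon^p$. We now identify this source.

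**Lemma 5.3.** *Suppose that $\bar\beta\le R^C\epsilon^p$, $\epsilon_j>e^{-\sqrt R}$ and $\epsilon_{j+1}\le2\epsilon_j$. Then, for $t\in I_j$ and $0\le\pm x\le R$,*
$$w(t,x)=\epsilon\sum_{\kappa\in\mathcal K}a_\kappa^\pm(t)\,e^{i(\kappa^2-1)t-\kappa(|x|-x_*)}+O(R\,\mathfrak m/T). \tag{5.5}$$
*Here $\mathcal K\subset(0,1-\gamma)$ is a finite set depending only on $p$. The $a^\pm_\kappa$ are polynomials of bounded degree, and $\max_{\kappa,\pm}\sup_{I_j}|a_\kappa^\pm|\sim1$.*

*Proof.* We first show that $w$ is much smaller than $\mathfrak m$ near the origin. Use (2.4), (5.2), the equation for $P_d\chi_Rw$, and $P_0w(0)=0$. They show that on $I_{j+1/2}\times[-R,R]$, as a vector in $\mathbb R^2$,
$$w=\sum_l\operatorname{Re}(e^{i\lambda_lt}\xi_l)+O(A^C\epsilon^{2\gamma}),\qquad\xi_l\in\ker(\mathcal L-i\lambda_l).$$
Evaluate this at $\pm x_0$, where $e^{-x_0}=\epsilon^{\gamma/2}$. There $\mathfrak m\gtrsim\epsilon^{3\gamma/2}$ dominates the error. By independence of the exponentials in $t$, we get $|\xi_l(\pm x_0)|\lesssim\epsilon^\gamma e^{-(1-\gamma)x_0}$.

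Since $\sqrt{1-\lambda_l}<1-\gamma$, Lemma 2.1 now gives $|w|\lesssim\epsilon^{\gamma+2\gamma'}$ for a small fixed $\gamma'>0$. Define $x_1$ by $e^{-x_1}=\epsilon^{\gamma'}$. Then
$$|w|\le\mathfrak m/T\qquad\text{for }|x|\le x_1+1. \tag{5.6}$$

Write $W=\sum_\nu W_\nu$, where $e^{i\nu t}W_\nu$ is a polynomial in $t$. Choose $\mathsf k_\nu\in C_c^\infty(\mathbb R,\mathbb C)$ such that convolution with $\mathsf k_\nu$ extracts the $\nu$ component of every element of $\mathcal P_q$. Set $w_\nu=\mathsf k_\nu*w$. Then $w_\nu-W_\nu$ and its time derivative are $O(A^C\epsilon^p)$, which is $O(\mathfrak m/T)$.

Also $|w_\nu|\lesssim\mathfrak m$. Markov's inequality for polynomials on $I_j$ therefore gives $i\partial_tw_\nu=\nu w_\nu+O(\mathfrak m/T)$. For $x_1\le x\le R$ we have
$$iw_t+w_{xx}-w=f(\phi)-f(\phi+w)=O(\mathfrak m/T).$$
Consequently
$$\partial_x^2w_\nu-\kappa^2w_\nu=O(\mathfrak m/T),\qquad\kappa=\sqrt{1-\nu},$$
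and $\kappa\ne0$ by condition 3.

Since $\mathfrak m\sim\epsilon^\gamma e^{-(1-\gamma)x}+\epsilon$, this equation has a particular solution of size $O(R\mathfrak m/T)$. So at each time
$$w_\nu=c_-e^{-\kappa x}+c_+e^{\kappa x}+O(R\mathfrak m/T).$$
On $[R-1,R]$ we have $|w_\nu|\le A^C\bar\beta\le\mathfrak m/T$. Hence $c_+e^{\kappa x}$ can be included in the error. So can $c_-e^{-\kappa x}$ if $\kappa$ is imaginary. By (5.6), the same is true if $\kappa\ge1-\gamma$.

For the remaining $\kappa$ we determine $c_-$ by evaluating at $x_*$. This gives (5.5) for $x\ge x_1$, with $a_\kappa^+=\epsilon^{-1}e^{i\nu t}W_\nu(t,x_*)=O(1)$. For $0\le x\le x_1$ both sides of (5.5) are $O(R\mathfrak m/T)$. Negative $x$ is treated in the same way.

Finally, by minimality of $\epsilon_j$, we have $|w|\ge\mathfrak m/2$ somewhere in $I_j\times[-R,R]$. So the $a^\pm_\kappa$ are not all small. ∎

The next statement is proved in Section 6. It concerns a sequence of values of $R$ tending to infinity, and all quantities may depend on $R$. For bounded constants $a_\kappa^\pm$ set
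$$U^\pm(t,y)=e^{it-y}+\sum_{\kappa\in\mathcal K}a_\kappa^\pm e^{i\kappa^2t-\kappa y},\qquad F^\pm=f(U^\pm)-1_{y\le0}\,e^{it}\,\mathcal T_{e^{-y}}\big(e^{-it}U^\pm-e^{-y}\big). \tag{5.7}$$
The functions $F^\pm$ decay exponentially in $|y|$, uniformly in $t$.

**Proposition 5.4 (Zeros radiate).** *Suppose that $\max_\kappa|a_\kappa^+|\gtrsim1$, $x_*\to\infty$ and $x_*\le R$. Along a subsequence there are bounded points $(t_0,y_0)$, a fixed $\mathsf g\in C_c^\infty(1,2)$ and constants $C_1,C_2\geq1$ with the following property. Let $N=R^{C_1}$, let $\tau$ be any fixed polynomial, and set*
$$\psi^+=\int e^{i\xi(y-y_0)-i\xi^2(t-t_0)}\,\mathsf g\Big(\frac\xi N\Big)\frac{d\xi}N,\qquad\psi^-=\int e^{-i\xi(y+2x_*+y_0)-i\xi^2(t-t_0)}\,\tau\Big(\frac1\xi\Big)\mathsf g\Big(\frac\xi N\Big)\frac{d\xi}N.$$
*Then for large $R$*
$$\Big|\iint\big(F^+\overline{\psi^+}+F^-\overline{\psi^-}\big)\,dt\,dy\Big|\ge R^{-C_2}. \tag{5.8}$$

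Along such a sequence, we call a quantity *negligible* if it is $O(R^{-a})$ for every $a$.

**Lemma 5.5.** *For every $C_3$, if $n$ is large enough then $\epsilon_3^p\le R^{-C_3}\bar\beta$.*

*Proof.* Otherwise there is a sequence of counterexamples with $n\to\infty$. Along it, every fixed positive power of $A^{-1}$ or of $\delta$ is negligible. Since $\bar\beta\ge e^{-\sqrt R/2}$, we have $\epsilon_3>e^{-\sqrt R}$. The numbers $\epsilon_j$ lie in $[e^{-\sqrt R},1]$, so $\epsilon_{j+1}\le2\epsilon_j$ for some $3\le j\le R-1$. Lemma 5.3 applies to this $j$.

*Step 1: the tail does not radiate.* After a reflection in $x$, Markov's inequality gives $\max_\kappa|a_\kappa^+(t)|\gtrsim1$ on a subinterval of $I_j$ of length $\gtrsim T$. Apply (5.4) with $\mu=\mu_0$. At some time of this subinterval, the integral in (5.4) has $L^{2,-2}$ norm at most $R^CA^{-1/4}\epsilon^p$. Translate this time to $0$, and freeze the coefficients $a^\pm_\kappa$ there. For $|t|\le2A$ this changes (5.5) by $O(\mathfrak m/A)$.

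Let $F(t,x)=e^{-it}F^\pm(t,|x|-x_*)$ for $\pm x>0$. The gradient of $\mathcal R$ with respect to $(\phi,w)$ is $O(\phi^{p-1}(\epsilon/\phi)^{2p})$ for $|x|\le x_*$, and $O(\epsilon^{p-1})$ elsewhere. So we may replace $w$ by the frozen sum and $\phi$ by $c_\phi e^{-|x|}$. This gives
$$\mathcal R(w)=\epsilon^p\big(F+O(A^{-1})\big)\qquad\text{for }|t|\le2A,\ |x|\le R.$$
We treat $\Pi(w)$ by Lemma 5.1, and the times $|s|>A$ by (2.1). We conclude that
$$\Big\|\int_{\mathbb R}e^{-s\mathcal L}P_c\,(i\mu_0*F)(s)\,ds\Big\|_{L^{2,-2}}\quad\text{is negligible.} \tag{5.9}$$

*Step 2: a test function.* Let $\mathbf e=e^{i\xi x-i(1+\xi^2)t}$. The function $\mathbf e\alpha_1+\overline{\mathbf e\alpha_2}$ solves the linearized equation if
$$2i\xi\alpha_1'+\alpha_1''+V_1\alpha_1+V_2\alpha_2=0,\qquad-(2\xi^2+2)\alpha_2+2i\xi\alpha_2'+\alpha_2''+V_1\alpha_2+V_2\alpha_1=0.$$
Solve these equations recursively in powers of $1/\xi$, with $\alpha_1(+\infty)=1$. Truncate the series so that the residual is $O(\xi^{-n_0})$. The residual and $\alpha_2$ decay exponentially in $|x|$. The function $\alpha_1$ tends exponentially to $1$ at $+\infty$, and to a polynomial $\tau(1/\xi)$ at $-\infty$.

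With the data of Proposition 5.4, set
$$\Psi=\int\big(\mathsf c\,\mathbf e\alpha_1+\overline{\mathsf c\,\mathbf e\alpha_2}\big)\,d\xi,\qquad\mathsf c(\xi)=N^{-1}\mathsf g(\xi/N)\,e^{i\xi^2t_0-i\xi(x_*+y_0)}.$$
Integrations by parts in $\xi$ give
$$\|\Psi(0)\|_{L^{2,2}}\lesssim N^C,\qquad\|(\partial_t-\mathcal L)\Psi\|_{L^1(\mathbb R,L^{2,2})}\lesssim N^{C-n_0},$$
with $C$ independent of $n_0$. Since $\Psi$ oscillates at frequency $N$ in $x$ and $N^2$ in $t$, both $P_d\Psi$ and $\mathsf k_0(-\cdot)*\Psi$ are negligible in $L^1(\mathbb R,L^{2,-2})$. By (2.1), $\Psi(s)-e^{s\mathcal L}P_c\Psi(0)$ is $O(N^{C-n_0})$ in the same space.

Now pair (5.9) with $\Psi(0)$ through $\Omega$. We obtain
$$\operatorname{Re}\iint F\,\overline\Psi\,dt\,dx=O(N^{C-n_0}).$$
Since $x_*/\log R\to\infty$, the region $|x|\le x_*/2$ contributes negligibly. In the remaining region we may replace $\Psi$ by $e^{-it}\psi^\pm(t,|x|-x_*)$, again with a negligible error.

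Repeating the argument with $i\mathsf g$ in place of $\mathsf g$, we find that the left side of (5.8) is $O(N^{C-n_0})$. For large $n_0$ this contradicts (5.8). ∎

*Proof of Proposition 3.2.* Since $|w(0)|\lesssim\epsilon_3^\gamma$ on $|x|\le R$, Lemma 5.5 gives (3.6) with $K=2p/\gamma$.

By condition 3, $(qq_d)(\pm i)\ne0$. So there is a smooth filter $\mu$ with $\int e^{is}\mu(s)\,ds=1$. By (5.3) with $j=2$ and by Lemma 5.5,
$$\|\mu*w\|_{L^2(I_1\times\Sigma)}\lesssim R^{-1}T^{1/2}\bar\beta.$$
Let $\mathsf h$ be a test function of integral one supported in one component of $\Sigma$. Set $m(t)=e^{it}\int\mathsf h\,w\,dx$. On that component $|w|\lesssim|m|+\|w_x\|_{L^2(\Sigma)}$. The equation gives $|\dot m|\lesssim\|w_x\|_{L^2(\Sigma)}+A^{-1}\beta$. Finally,
$$e^{it}\int\mathsf h\,(\mu*w)\,dx=\int e^{is}\mu(s)\,m(t-s)\,ds=m(t)+O\Big(\int_{t-1}^t|\dot m|\Big).$$
These bounds yield (3.7). ∎

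## 6. Radiation from zeros: proof of Proposition 5.4

### 6.1. A single zero

Give the monomial $t^ay^{a'}$ the degree $2a+a'$. The homogeneous polynomial solutions of $iU_t+U_{yy}=0$ are the multiples of
$$H_k=e^{it\partial_y^2}y^k=y^{k-2\lfloor k/2\rfloor}\prod_{a=1}^{\lfloor k/2\rfloor}(y^2+ih_at).$$
The $h_a$ are positive and distinct, because Hermite polynomials have simple real roots. Each factor $y^2+ih_at$ has nonnegative real part. So the product has index zero at the origin of $\mathbb R^2$.

Let $\tilde U$ be holomorphic and equal to $H_k$ plus terms of higher degree. Apply the implicit function theorem to $s^{-k}\tilde U(s^2,sz)$. The roots of $\tilde U(t,\cdot)$ near zero are
$$y=\pm\sqrt{-ih_at}\,(1+o(1))\qquad\text{and, if $k$ is odd,}\qquad y=X(t). \tag{6.1}$$
By the symmetry $(s,z)\to(-s,-z)$, the function $X$ is holomorphic in $t$, and $X(0)=0$.

**Lemma 6.1.** *Let $\tilde U$ be as above, and sufficiently close to $H_k$ on a large fixed polydisc. If $k$ is odd, assume that $\operatorname{Im}X(t)=\mathsf b\,t^l\,\mathsf u(t)$ for real $t$. Here $l\ge1$, $\mathsf b\in\mathbb R$, and $\mathsf u$ is holomorphic, close to $1$, with $\mathsf u(0)=1$. If $k$ is even, set $\mathsf b=0$. Let*
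$$\mathcal F(\xi)=\iint\chi(t)\chi(y)\,f(\tilde U)\,e^{i\xi^2t-i\xi y}\,dt\,dy.$$
*Then, as $\xi\to+\infty$ and as $\xi\to-\infty$, there are asymptotic expansions*
$$\mathcal F(\xi)\sim\sum_{a\ge0}c_a|\xi|^{-kp-3-a}+|\mathsf b|^p\mathsf b\sum_{a\ge0}d_a|\xi|^{-\mathfrak e-a},\qquad\mathfrak e=kp+3+(2l-1)(p+1).$$
*For fixed $k$ and $l$, coefficients and remainders are bounded uniformly in $\tilde U$. For odd $k$, the coefficient $d_0$ is nonzero and independent of $\tilde U$.*

*Proof.* If $k$ is even, $H_k$ does not vanish away from the origin. Then $f(\tilde U)$ is a sum of homogeneous functions of degrees $kp+a$, smooth away from the origin, plus a remainder as regular as we wish. Their Fourier transforms give the first series. If $k$ is odd, the same argument applies to $(1-\chi(y/|t|^{1/2}))f(\tilde U)$.

In the remaining part put $t=\pm s^2$ and $y=sz$. Then $\tilde U=s^k(z-Z(s))g_\pm(s,z)$, where $Z=X(\pm s^2)/s$ and $g_\pm$ is smooth and does not vanish on the support. Since $f$ is multiplicative, after a translation in $z$ this part equals
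$$\sum_\pm2\int_0^\infty s^{kp+2}e^{\pm i\xi^2s^2}\int f(z-ih)\,G_\pm(s,\xi s,z)\,dz\,ds,\qquad h=\operatorname{Im}Z(s). \tag{6.2}$$
Here $G_\pm(s,\sigma,z)$ is $e^{-i\sigma(z+\operatorname{Re}Z)}$ times a smooth compactly supported function of $(s,z)$. Moreover $G_\pm(0,\sigma,0)=f(\partial_yH_k(\pm1,0))$.

The Fourier transform of $(z^2+h^2)^{(p-1)/2}$, with dual variable $\nu$, is
$$\frac{2\sqrt\pi}{\Gamma(\frac{1-p}2)}\Big(\frac{2|h|}{|\nu|}\Big)^{p/2}K_{p/2}(|h\nu|).$$
At $\nu=0$ this is understood by analytic continuation in $p$. Express the Bessel function $K_{p/2}$ through $I_{\pm p/2}$, and apply $i\partial_\nu-ih$. We obtain
$$\widehat{f(\cdot-ih)}(\nu)=\widehat{f|_{\mathbb R}}(\nu)\,m_1(h\nu)+|h|^ph\,m_2(h\nu),\qquad m_2(0)=-i\sqrt\pi\,\frac{\Gamma(-p/2)}{\Gamma(\frac{1-p}2)}\ne0.$$
After moving the part of $m_2$ away from the origin into $m_1$, both are Schwartz functions. So the inner integral in (6.2) equals
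$$J_1(s,\sigma)+|h|^ph\,J_2(s,\sigma),\qquad \sigma=\xi s,$$
where $|\partial_s^a\partial_\sigma^{a'}J_i|\lesssim\langle\sigma\rangle^{a+C}$ and $J_2(0,\sigma)=m_2(0)G_\pm(0,\sigma,0)$. Also
$$|h|^ph=(\pm1)^l\,|\mathsf b|^p\mathsf b\;s^{(2l-1)(p+1)}\,\mathsf u(\pm s^2)^{p+1}.$$

Let $J$ be any function with these bounds and compact support in $s$. For $\mathfrak a>0$ and $\xi>0$,
$$\int_0^\infty s^{\mathfrak a-1}e^{\pm i\xi^2s^2}J(s,\xi s)\,ds=\xi^{-\mathfrak a}\int_0^\infty\sigma^{\mathfrak a-1}e^{\pm i\sigma^2}J(\sigma/\xi,\sigma)\,d\sigma.$$
On the support $\sigma\lesssim\xi$, so all $\sigma$ derivatives of $J(\sigma/\xi,\sigma)$ are $O(\langle\sigma\rangle^C)$. Repeated integration by parts in $\sigma\ge1$ shows that the last integral is a smooth function of $1/\xi\in[0,1]$. The case $\xi<0$ is identical. This gives the expansion.

Finally, $\partial_yH_k(1,0)$ and $\partial_yH_k(-1,0)$ are nonzero and equal up to sign. So $d_0$ is a nonzero multiple of $\Gamma(\mathfrak e/2)\big(e^{i\pi\mathfrak e/4}\pm e^{-i\pi\mathfrak e/4}\big)$. This is not zero, because $\mathfrak e$ is irrational. ∎

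### 6.2. Choice of the zero

Passing to a diagonal subsequence, we may assume that each quantity below is either negligible or at least $R^{-C}$ in modulus, for some $C$.

Let $U=U^\pm$, and let $\mathfrak s(y)$ be the largest modulus of its terms in (5.7). For real $(t_0,y_0)$, the functions $U(t_0+\cdot,y_0+\cdot)/\mathfrak s(y_0)$ lie in a compact family of entire solutions. No member of this family vanishes identically at $t=0$.

Expand such a function as $\sum c_aH_a$. We call *order* of the point $(t_0,y_0)$ the first $k$ for which $c_k$ is not negligible. For $r=R^{-C}$ with $C$ large,
$$U(t_0+r^2t,\,y_0+ry)=\mathfrak s(y_0)\,c_kr^k\big(\tilde U(t,y)+\text{negligible}\big), \tag{6.3}$$
with $\tilde U\to H_k$ satisfying the hypotheses of Lemma 6.1. Indeed, we first drop the terms with $a<k$. If $k$ is odd, we then factor out $y-X(t)$ and examine the Taylor coefficients of $\operatorname{Im}X$.

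* If all of them are negligible, then after decreasing $r$ we may replace $\operatorname{Im}X$ by $0$, so that $\mathsf b=0$.
* Otherwise we drop those preceding the first non-negligible one, and decrease $r$. Then $|\mathsf b|\ge R^{-C}$.

**Lemma 6.2.** *There is a bounded sequence of real zeros $(t_0,y_0)$ of $U^+$ which has odd order and $|\mathsf b|\ge R^{-C}$.*

*Proof.* We may assume that $U^+\to U_\infty$. Let $\kappa<1$ be the smallest rate whose coefficient in $U_\infty$ is nonzero. Choose $y_+$ so large that $e^{it-y}$ dominates $U_\infty$ for $y\le-y_+$, while the term of rate $\kappa$ dominates for $y\ge y_+$.

By (6.1), the real zero set of $U_\infty$ consists of isolated points and of finitely many disjoint analytic graphs $y=X_i(t)$, $t\in\mathbb R$. The function $\tilde V=U_\infty/\prod_i(y-X_i(t))$ has only isolated zeros.

Consider its winding number on the boundary of a long rectangle $[-S,S]\times[-y_+,y_+]$, chosen so that the boundary avoids these zeros. On the sides $y=-y_+$ and $y=y_+$, the argument increases with $t$ by $2S+O(1)$ and by $2\kappa^2S+O(1)$ respectively. On the other two sides it changes by $O(1)$. The reason is that $\operatorname{Re}U_\infty(t,\cdot)$ is a real exponential sum, so it either vanishes identically or has boundedly many zeros.

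Hence $\tilde V$ has a zero of nonzero index. This zero cannot lie on a graph, because there the leading part of $\tilde V$ is $\prod(y^2+ih_at)$. So $U_\infty$ has an isolated real zero of nonzero index.

Near this point, let $\mathcal W(t,y)$ be the Weierstrass polynomial of $U^+$ in $y$. Let $\operatorname{Res}(t)$ be the resultant of $\mathcal W(t,y)$ and $\overline{\mathcal W(\bar t,\bar y)}$. For $U_\infty$ this resultant is not identically zero. Indeed, by (6.1), at nearby real times no root is real and no two roots are conjugate.

By Hurwitz's theorem, the resultant for $U^+$ has boundedly many zeros $t_i$. For real $(t,y)$ near our point,
$$|U^+(t,y)|\gtrsim|\operatorname{Res}(t)|\gtrsim\prod_i|t-t_i|. \tag{6.4}$$
So $U^+$ has boundedly many real zeros there, and their total index is nonzero. Group together the zeros at negligible distance from each other. One group has nonzero total index. Pick $(t_0,y_0)$ in that group.

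For $r=R^{-C}$ with $C$ large, the box $|t-t_0|\le r^2$, $|y-y_0|\le r$ contains exactly this group. If the order were even, (6.3) would give winding number zero on its boundary. So the order is odd.

If $\mathsf b=0$, then $U^+$ would be negligible along a real curve during a time $r^2$. This contradicts (6.4). ∎

### 6.3. End of the proof

Fix $(t_0,y_0)$ as in Lemma 6.2. Each function $U^\pm(t_0,\cdot)$ has boundedly many zeros in the strip $|\operatorname{Im}y|\le1$. Indeed, one term dominates outside boundedly many intervals of bounded length, and on these intervals we use compactness.

For each sign, list the real parts $y_i\le R$ of these zeros, identifying those at negligible distance. They are bounded below, and $y_0$ belongs to the list for $U^+$. Choose $r=R^{-C}$ so small that (6.3) holds at all the points $(t_0,y_i)$, and that the points in each list are at least $5r$ apart.

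Let $\chi_i=\chi(\frac{t-t_0}{r^2})\chi(\frac{y-y_i}r)$, and write
$$F^\pm=\sum_i\chi_if(U^\pm)+F^\pm_{\rm reg}.$$

*The regular part.* By compactness, $|U^\pm(t_0,y)|\gtrsim r^C\mathfrak s(y)$ if $y\le R-1$ and $|y-y_i|\ge r$ for all $i$. This bound persists for $|t-t_0|\le r'$, where $r'$ is another negative power of $R$. Thus $|\partial_t^aF^\pm_{\rm reg}|\lesssim_aR^{Ca}$ for these times and $|y|\le R-1$.

Let $N=R^{C_1}$ with $C_1$ large. The time frequencies of $\psi^\pm$ are of size $N^2$. Integrating by parts in $t$, with a smooth cutoff, shows that these times contribute negligibly to $\iint F^\pm_{\rm reg}\overline{\psi^\pm}$.

For $|t-t_0|\ge r'/2$ and $|y|\le R$, the phase of $\psi^\pm$ is not stationary in $\xi$. So $\langle t\rangle^2\psi^\pm$ is negligible there. The region $|y|\ge R-1$ contributes negligibly, by the exponential decay of $F^\pm$.

*The singular parts.* By (6.3), up to a negligible error, the point $y_i$ contributes
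$$f\big(\mathfrak s(y_i)c_kr^k\big)\,r^3\int\overline{\mathsf g(s)}\,e^{-iNsd}\,\mathcal F_i(\pm rNs)\,ds. \tag{6.5}$$
For $U^+$ we have $d=y_i-y_0$. For $U^-$ we have $d=-y_i-2x_*-y_0$, and there is an additional factor $\overline{\tau(1/(Ns))}$ in the integral.

At every point except the chosen one, $|d|\ge r$. Insert the expansion of Lemma 6.1 to arbitrarily high order, and integrate each term by parts in $s$. This shows that (6.5) is negligible at all these points.

At the chosen point, $d=0$. The difference $\mathfrak e-kp-3=(2l-1)(p+1)$ is not an integer. So we can fix $\mathsf g$ such that
$$\int\overline{\mathsf g}\,s^{-\mathfrak e}\,ds=1,\qquad\int\overline{\mathsf g}\,s^{-kp-3-a}\,ds=0\quad\text{for the integers }0\le a\le\mathfrak e+1.$$
The integral in (6.5) then equals
$$(rN)^{-\mathfrak e}\Big(d_0|\mathsf b|^p\mathsf b+O\big((rN)^{-1}\big)\Big).$$
The quantities $\mathsf b$, $r$ and $\mathfrak s(y_0)c_k$ are bounded below by powers of $R$ that do not depend on $N$. Fixing $C_1$ large gives (5.8). ∎

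## 7. Almost convexity: proof of Proposition 3.3

By (3.2) there is a Lipschitz function $\mathcal G(t,x)$ with
$$\mathcal G_t=\int\operatorname{sgn}(x'-x)\,\mathbf j\,dx',\qquad\mathcal G_x=-\int\operatorname{sgn}(x'-x)\,\rho\,dx'.$$
It satisfies $\mathcal G_{xx}=2\rho$. For every $\sigma\in\mathbb R$,
$$(\partial_t+\sigma\partial_x)^2\mathcal G=8\big|u_x-\tfrac i2\sigma u\big|^2-2\rho_{xx}-2c_p|u|^{p+1}. \tag{7.1}$$
For a gas with nonnegative pressure such a potential is convex, see Serre [13]. Here convexity fails, but only by a sublinear amount.

**Lemma 7.1.** *On any segment of the $(t,x)$ plane of time length $s\ge1$, the graph of $\mathcal G$ lies below its chord up to an error $O(s^\theta)$.*

*Proof.* Let $\mathcal G^h$ be the mollification of $\mathcal G$ in $x$ by a nonnegative kernel at scale $h\ge1$, supported in $[-h,h]$. If the segment is $x(t)=x_0+\sigma t$, set
$$\Phi(t)=\max_{y}\Big(\mathcal G^h\big(t,x(t)+y\big)-\frac{y^2}{h^2}\Big)=\mathcal G(t,x(t))+O(h^2).$$
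Let $x_1=x(t)+y$ correspond to a maximum. The second difference of $\mathcal G^h(t,\cdot)$ at $x_1$ with step $4h$ is at most $32$. Since $\mathcal G_{xx}=2\rho$, it follows that
$$\int_{|x-x_1|\le2h}\rho\,dx\lesssim h^{-1}.$$
The $H^1$ bound then gives $|u|^2\lesssim h^{-1/2}$ on $|x-x_1|\le h$.

By (7.1), $\Phi$ is therefore touched from below at every time by a $C^2$ function whose second derivative at that time is at least $-Ch^{-2-(p-1)/4}$. So $\Phi+Ch^{-2-(p-1)/4}t^2$ is convex. The error for $\mathcal G$ is thus $O(h^2+s^2h^{-2-(p-1)/4})$. Take $h^2=s^\theta$. ∎

For $|\sigma|\le\frac12\|\phi\|_2^2$, set $g_\sigma(t)=\min_x(\mathcal G(t,x)+\sigma x)$. This is a Lipschitz function of $t$. Applying Lemma 7.1 to the segment joining two minimizers shows that $g_\sigma$ also lies below its chords up to $O(s^\theta)$.

Let $\mathsf d(t,t')$ be the slope of $g_\sigma$ between $t$ and $t'$. For $1\le s\le s'\le2s$ we get
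$$\mathsf d(t,t+s)\le\mathsf d(t,t+s')+Cs^{\theta-1},\qquad\mathsf d(t-s,t)\ge\mathsf d(t-s',t)-Cs^{\theta-1}.$$
Summing a geometric series extends both inequalities to all $s'\ge s$.

The first inequality, at $t=0$, shows that $\ell=\lim g_\sigma(t)/t$ exists. Letting $s'\to\infty$ in it gives $\mathsf d(t,t+s)\le\ell+Cs^{\theta-1}$. The second, with $s'=t$, gives $\liminf_{t\to\infty}\mathsf d(t-s,t)\ge\ell-Cs^{\theta-1}$. So $g_\sigma$ satisfies the conclusion of Proposition 3.3.

By (1.2), the minimum defining $g_\sigma$ is attained within $O(1)$ of $Y(t)$. Hence
$$g_0=\mathcal G(t,Y)+O(1),\qquad g_\sigma-g_0=\sigma Y+O(1).$$
This settles the case $G=Y$.

For the other case, let $\varphi_\infty=\varphi(+\infty)\sim A$ and $\Phi_1(x)=\int_0^x(\varphi-\varphi_\infty\operatorname{sgn})=O(A^2)$. Then
$$\mathcal I=\frac d{dt}\Big(\varphi_\infty\,\mathcal G(t,Y)+\int\Phi_1(x-Y)\rho\,dx\Big).$$
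So $\int_0^t\mathcal I=\varphi_\infty\big(g_0(t)-g_0(0)\big)+O(A^2)$, which completes the proof. ∎

## 8. Proof of Proposition 1.2

Condition 2 fails only on a discrete set, by [6, §1]. It remains to treat condition 3.

Let $\alpha=(p-1)/2$. In the variable $y=\alpha x$, the operator $\mathcal L$ is an analytic family of type (A) in $p$. By Lemma 2.1 and semisimplicity, each internal mode is algebraically simple in its parity class. So it lies on an analytic branch $\lambda(p)$.

A branch cannot reach $0$ inside $(1,5)$, because the generalized kernel has constant dimension. It can therefore be continued as long as it stays away from $1$. There are countably many branches. It thus suffices to exclude that an identity
$$\sum_i m_i\lambda_i(p)\equiv1,\qquad m_i\in\mathbb Z, \tag{8.1}$$
holds on an interval. We use two facts.

*(a) A branch defined on an interval $(1,p_1)$ tends to $0$ as $p\to1$.* Branches of the same parity do not cross, so the rank of the branch within its parity class is constant. The numbers $\lambda^2$ are min–max values of $L_-^{1/2}L_+L_-^{1/2}\le L_-^2$, see [2, §2.2]. The operator $L_-$ has the eigenvalues $1-(1-a\alpha)^2$ for the integers $0\le a<1/\alpha$, with alternating parity. For fixed $a$ these tend to $0$ as $p\to1$.

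*(b) Branches are nondecreasing for $p\le5/2$.* Let $\mathsf S=\phi\,\partial_x\phi^{-1}$. The mirror identity of Chang et al. [2, §3] gives $\mathsf S^2L_+L_-=L_2L_3\mathsf S^2$, where
$$L_2=-\alpha^2\partial_y^2+1-(1-\alpha)\operatorname{sech}^2y,\qquad L_3=-\alpha^2\partial_y^2+1-(1-\alpha)(1-2\alpha)\operatorname{sech}^2y.$$
If $L_+L_-h=\lambda^2h$ with $\lambda\ne0$ and $h\ne0$, then $g=\mathsf S^2h$ is nonzero and $L_3g=\lambda^2L_2^{-1}g$. Differentiating in $\alpha$ gives
$$\partial_\alpha(\lambda^2)\,\langle L_2^{-1}g,g\rangle=\langle(\partial_\alpha L_3)g,g\rangle+\lambda^2\langle(\partial_\alpha L_2)L_2^{-1}g,L_2^{-1}g\rangle .$$
For $\alpha\le3/4$ we have $L_2>0$, $\partial_\alpha L_2\ge0$ and $\partial_\alpha L_3\ge0$. This proves (b).

Suppose (8.1) holds on an interval meeting $(1,5/2)$. By (b), all its branches continue down to $p=1$. By analyticity and (a), we get $0=1$.

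Otherwise the interval lies in $[5/2,5)$. For $p\ne3$ in this range there is only one internal eigenvalue, by [2, Theorems 3.7–3.8]; see also [6, Prop. 1.2]. Then (8.1) makes its branch constant. A constant branch continues to all of $(1,5)$, which contradicts (a). ∎
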